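\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\gp}[1]{\langle #1\rangle}

\title{SOLUBLE GROUPS WITH BOOLEAN ALGEBRA OF RATIONAL SETS AND AMENABLE AUTOMATIC GROUPS ARE VIRTUALLY ABELIAN}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A finitely generated soluble group whose rational subsets are closed under intersection is virtually abelian. So is every amenable automatic group. The proofs are short and elementary. They give, as special cases, the theorems of Roman'kov and his collaborators on polycyclic, metabelian and soluble FP$_\infty$ groups with boolean algebra of rational sets, and on soluble biautomatic groups.
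\end{abstract}

\section{Introduction}

This paper concerns two conditions on a soluble group $G$, both expressed by finite automata: that the class $Rat(G)$ of its rational subsets is a boolean algebra, and that $G$ is biautomatic. Bazhenova \cite{B} showed that a finitely generated nilpotent group satisfies the first condition only if it is virtually abelian. Roman'kov \cite{R}, building on work with Bazhenova, proved the same for polycyclic groups, metabelian groups and soluble groups of type FP$_\infty$, and conjectured it for all finitely generated soluble groups. His paper also contains the theorem of Bazhenova, Noskov, Remeslennikov and Roman'kov that soluble biautomatic groups are virtually abelian.

The proofs in \cite{R} depend on Kirkinskij's classification of metabelian Howson groups, Kropholler's theorem on soluble groups of type FP$_\infty$, the structure theory of soluble groups of finite rank, and the subgroup theorems of Gersten and Short \cite{GS}. We give direct proofs that use none of these. One argument treats all soluble groups, so the metabelian and FP$_\infty$ cases need no separate discussion, and the conjecture follows (Theorem \ref{th:sol}). For biautomatic groups we use only the automatic structure and an invariant measure (Theorem \ref{th:aut}). This also proves Thurston's conjecture that soluble automatic groups are virtually abelian. The survey \cite[\S2.3.1]{Rees} lists that conjecture as open and describes the known nilpotent and polycyclic cases.

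For background see \cite{Gil} on rational sets and \cite{E} on automatic groups. Several ideas below are borrowed. Three come from \cite{R}: pumping an orbit in a lattice, forcing two exponents to agree by means of a commuting element, and trapping the conjugates of an element in a rational subset of its normal closure. The use of the subgroups $N(a,t)$ and of free submonoids goes back to Milnor \cite{Mil} and Rosenblatt \cite{Ros}. Loops in automata for unique normal forms were studied by Gilman \cite{Gil2}, and central loops by Mosher \cite{Mos}. Obtaining commuting elements from a repeated word difference is a standard device; compare \cite{GS}.

\section{Preliminaries}

For a subset $X$ of a group $G$, let $X^*$ be the submonoid generated by $X$, and let $X^+=XX^*$. The class $Rat(G)$ of {\it rational sets} is the least class that contains the finite subsets and is closed under union, product and $X\mapsto X^*$. It contains all finitely generated subgroups. It is a {\it boolean algebra} if it is also closed under intersection and complement in $G$.

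A {\it finite automaton} over $G$ is a finite directed graph with edges labelled in $G$, one initial vertex and a set of terminal vertices. The {\it value} of a path is the product of its labels. A path is {\it accepted} if it leads from the initial vertex to a terminal one, and a {\it loop} is any closed path. A set is rational exactly when it is the set of values of the accepted paths of some automaton \cite{Gil}. We always discard vertices that lie on no accepted path.

We need two classical facts (see \cite{Gil}), and include their proofs.

\begin{lemma}\label{le:rat}
Let $R\in Rat(G)$.
\begin{enumerate}
\item[(a)] The subgroup $\gp{R}$ is finitely generated.
\item[(b)] If $R$ is infinite, then $R\supseteq q^*r$ for some $q,r\in G$ with $q\ne1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $R\neq\emptyset$ and take an automaton for $R$. For each vertex $v$, let $g_v$ be the value of a shortest path from the initial vertex to $v$, and $h_v$ the value of a path from $v$ to a terminal vertex.

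(a) An edge from $v$ to $w$ with label $x$ gives the element $g_vxg_w^{-1}=(g_vxh_w)(g_wh_w)^{-1}$ of $\gp R$. Every element of $R$ is a product of such elements and one $g_v$ with $v$ terminal.

(b) If all loops had value $1$, then $R$ would consist of values of paths without repeated vertices, and would be finite. So some loop, say at $v$, has value $c\ne1$. Take $q=g_vcg_v^{-1}$ and $r=g_vh_v$.
\end{proof}

In Sections \ref{se:pol}--\ref{se:sol} we fix a group $\Gamma$ such that $Rat(\Gamma)$ is closed under intersection. There, ``rational'' means rational in $\Gamma$.

\section{Polycyclic groups}\label{se:pol}

We use Kronecker's theorem: if all eigenvalues of a matrix in $GL_r(\mathbb Z)$ have modulus at most $1$, then they are roots of unity.

\begin{theorem}\label{th:pol}
Every polycyclic subgroup of $\Gamma$ is virtually abelian.
\end{theorem}

\begin{proof}
A finitely generated virtually abelian group has a characteristic free abelian subgroup of finite index. By induction along a polycyclic series, it therefore suffices to show that if $t\in\Gamma$ normalizes a subgroup $A\simeq\mathbb Z^r$, then the automorphism $\varphi(x)=txt^{-1}$ of $A$ has finite order.

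Suppose not. Then no positive power of $t$ lies in $A$. Hence, for any $a\in A$, the rational set $S=(at)^*(t^{-1})^*\cap A$ consists, in additive notation, of the elements
$$x_n=a+\varphi a+\dots+\varphi^{n-1}a,\qquad n\ge0.$$
We choose $a$ and a homomorphism $f:A\to\mathbb C$ as follows. If $\varphi$ has an eigenvalue $\lambda$ with $|\lambda|>1$, take $f\varphi=\lambda f$ and $f(a)=1$. Then $f(x_n)=(\lambda^n-1)/(\lambda-1)$. Otherwise, after replacing $t$ by a power, $\varphi\neq 1$ is unipotent. Take $a$ such that $z=\varphi a-a$ is nonzero and fixed by $\varphi$, and take $f(a)=f(z)=1$. Then $f(x_n)=n(n+1)/2$.

In both cases $\min_{m\ne n}|f(x_m)-f(x_n)|\to\infty$ as $n\to\infty$. So $S$ is infinite and contains no infinite arithmetic progression, contrary to Lemma \ref{le:rat}(b).
\end{proof}

\section{Two-generator subgroups}

Let $G\le\Gamma$, and put
$$T=T(G)=\{z\in G\mid \text{every $g\in G$ has a positive power commuting with $z$}\}.$$
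For $a,t\in G$ write
$$a_i=t^iat^{-i},\qquad N=N(a,t)=\gp{a_i\mid i\in\mathbb Z},\qquad P_k=\gp{a_i\mid i\ge k}.$$
If $a$ lies in both $\gp{a_1,\dots,a_k}$ and $\gp{a_{-k},\dots,a_{-1}}$, then conjugation by powers of $t$ shows that $N=\gp{a_1,\dots,a_k}$. So if $N$ is not finitely generated we may assume, replacing $t$ by $t^{-1}$ if necessary, that
\begin{equation}\label{eq:out}
a\notin P_1.
\end{equation}
We exclude this in two situations.

\begin{lemma}\label{le:inf}
If $T$ contains an element $z$ of infinite order, then $N$ is finitely generated.
\end{lemma}

\begin{proof}
Assume \eqref{eq:out}. A positive word of length $n$ in the two letters $t$ and $at$ has value in $P_1t^n$ or in $aP_1t^n$, according to its first letter. Cancelling common prefixes, we see that distinct positive words of equal length have distinct values. The same then holds for words in $x=t^m$ and $y=(at)^m$, where $m>0$ is chosen so that $x$ and $y$ commute with $z$.

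If the values of two positive words $v,w$ in $x,y$ differ by a power of $z$, then they commute. So $vw$ and $wv$ are the same word, and $v,w$ are powers of a common word. In particular, for $i,j>0$,
\begin{equation}\label{eq:word}
\text{a positive word with value in $x^iy^j\gp z$ is a power of the word $x^iy^j$.}
\end{equation}
Hence the rational set $(xz)^+y^+\cap x^+(yz)^+$ consists of the pairwise distinct elements $w_n=x^ny^nz^n$, $n>0$. It contains a set $q^*r$ with $q\ne1$. The indices of $r,qr,q^2r,\dots$ cannot decrease forever, so three consecutive terms have the form $w_n,w_{n+d},w_p$ with $d>0$. Then
$$w_p=w_{n+d}\,w_n^{-1}\,w_{n+d}\in x^{n+d}y^dx^dy^{n+d}\gp z.$$
Now \eqref{eq:word} gives $n+d=p=d$, which is impossible.
\end{proof}

\begin{lemma}\label{le:main}
If $N'\subseteq T$ and every finitely generated subgroup of $N$ is polycyclic, then $N$ is finitely generated.
\end{lemma}

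\begin{proof}
Assume \eqref{eq:out} and put $E=\bigcap_kP_k$. An element of $N'$ lies in some $P_k$ and commutes with arbitrarily large powers of $t$, so it lies in $E$. Thus $E$ is normal in $\gp{a,t}$, the group $N/E$ is abelian, and $a\notin E$. No $t^k$ with $k>0$ lies in $N$, since otherwise $a\in a_kE\subseteq P_1$.

Choose $M>0$ so that each of $a,a^2,\dots,a^9$ lies either in $E$ or outside $P_M$. Put $u=t^M$ and $b_i=u^iau^{-i}$. For finite products we then have:
\begin{equation}\label{eq:digits}
\text{if $\textstyle\prod_i b_i^{c_i}\in E$ and all $|c_i|\le9$, then no $c_i$ equals $\pm1$.}
\end{equation}
Indeed, otherwise there is a least $i$ with $a^{c_i}\notin E$. For this $i$ we get $b_i^{c_i}\in P_{M(i+1)}$, that is, $a^{c_i}\in P_M$, contrary to the choice of $M$.

The rational set $Q=\bigl(\gp u\{1,a,a^{-1}\}\bigr)^4\gp u$ consists of all products of at most four elements $b_i^{\pm1}$ and a power of $u$. Put $s=(au)^5$. For a finitely generated subgroup $X\le E$, define
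$$Y_X=Q\ \cap\ (s^{-1})^+XQs^+\ \cap\ N\gp{u^9}.$$
This set is rational, because $N\gp{u^9}$ has finite index in $\gp{a,t}$ and so is finitely generated.

We claim that $Y_X\subseteq N$. Let $r\in Y_X$. Then $(au)^mr\equiv r'(au)^n \pmod E$ for some $r'\in Q$ and $m,n\ge5$. Let $r\in Nu^k$ and $r'\in Nu^l$. Since $(au)^m=b_0\cdots b_{m-1}u^m$, we obtain $m+k=l+n$ and
$$b_0\cdots b_{m-1}\equiv b_l\cdots b_{m+k-1}\,\theta \pmod E,$$
where $\theta$ is a product of at most eight elements $b_i^{\pm1}$. By \eqref{eq:digits}, every index in the symmetric difference of the integer intervals $[0,m)$ and $[l,m+k)$ occurs in $\theta$. So this difference has at most eight points. As $m+n\ge10$, the intervals meet, and the difference has exactly $|l|+|k|$ points. Thus $|k|\le8$. But $9$ divides $k$, so $k=0$, as claimed.

We apply the claim twice. Each commutator $b_jb_ib_j^{-1}b_i^{-1}$ lies in $Q\cap N'$ and commutes with a positive power of $s$, so it lies in $Y_{\{1\}}$. By Lemma \ref{le:rat}(a), the subgroup $B=\gp{Y_{\{1\}},b_0,\dots,b_4}$ of $N$ is finitely generated, hence polycyclic. Therefore $X=B\cap E$ is finitely generated. It is normal in $B$ and contains all these commutators, so conjugation by each of $b_0,\dots,b_4$ preserves every coset $Xb_i$. As $s=b_0\cdots b_4u^5$, it follows that
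$$sb_is^{-1}\in Xb_{i+5}\subseteq XQ\qquad(i\in\mathbb Z).$$
So every $b_i$ lies in $Y_X$. The subgroup $\gp{Y_X}$ of $N$ is finitely generated, and is therefore contained in some $P_k$. Taking $Mi<k$ gives $a_{Mi}\in P_{Mi+1}$, contrary to \eqref{eq:out}.
\end{proof}

\section{Soluble groups with boolean algebras of rational subsets}\label{se:sol}

\begin{theorem}\label{th:sol}
If $Rat(\Gamma)$ is closed under intersection, then every finitely generated soluble subgroup of $\Gamma$ is virtually abelian.
\end{theorem}

\begin{proof}
By Theorem \ref{th:pol}, it is enough to show that such a subgroup is polycyclic. By induction on the derived length, its derived subgroup is locally polycyclic. Adjoining the generators one at a time, we are reduced to the following statement: if $G=K\gp g\le\Gamma$, where $K\lhd G$ is soluble and locally polycyclic, then $G$ is locally polycyclic.

A finitely generated subgroup of $G$ lies in $\gp{N(a,g)\mid a\in S}\gp g$ for some finite $S\subseteq K$. So we need only show that $N(a,g)$ is finitely generated for all $a\in K$. By Lemma \ref{le:inf}, we may assume that all elements of $T=T(G)$ have finite order. We show that then $K\subseteq T$. This suffices, since an element of $T$ has finitely many conjugates under $\gp g$.

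We ascend the derived series of $K$. Let $D$ be a term with $D'\subseteq T$, and let $a\in D$, $t\in G$. By Lemma \ref{le:main}, the subgroup $N=N(a,t)$ of $D$ is finitely generated, hence polycyclic. Its subgroup $N'\subseteq T$ is periodic, hence finite. By Theorem \ref{th:pol}, the group $N\gp t$ is virtually abelian, so $a^m$ commutes with $t^m$ for some $m>0$. Thus all the elements $a_{mi}$ have the same $m$th power. They therefore take finitely many values in the finitely generated abelian group $N/N'$, and hence in $N$. So a positive power of $t$ commutes with $a$. This proves $D\subseteq T$.
\end{proof}

\begin{corollary}
A soluble group $G$ for which $Rat(G)$ is a boolean algebra is virtually abelian. In particular, this holds when $G$ is polycyclic, metabelian, or soluble of type {\rm FP}$_\infty$.
\end{corollary}

\begin{proof}
The set $G$ is the complement of $\emptyset$, so it is rational. By Lemma \ref{le:rat}(a), the group $G$ is finitely generated. Apply Theorem \ref{th:sol} with $\Gamma=G$.
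\end{proof}

\section{Amenable automatic and soluble biautomatic groups}

This section is independent of the preceding three. Let $A$ be a finite set that generates a group $G$ as a monoid. For a word $w$ over $A$, write $|w|$ for its length, $\bar w$ for its value in $G$, and $w(i)$ for its prefix of length $i$, with $w(i)=w$ when $i\ge|w|$.

If $G$ is {\it automatic}, then by \cite[Lemma 2.3.2 and Theorem 2.5.1]{E} there is a regular language $L$ over such an alphabet with the following properties.
\begin{enumerate}
\item[(A1)] The map $w\mapsto\bar w$ is a bijection from $L$ to $G$.
\item[(A2)] For each $g\in G$ there is a finite set $D_g\subseteq G$ such that, whenever $w,w'\in L$ and $\bar wg=\bar w'$, we have $\overline{w'(i)}\in\overline{w(i)}D_g$ for all $i\ge 0$.
\end{enumerate}
Here (A2) is the fellow traveller property, applied to the successive letters of a word for $g$. A {\it biautomatic} group is an automatic group satisfying a further condition on left multiplication, which we do not need.

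A group is {\it amenable} if it has a finitely additive probability measure $\mu$, defined on all subsets and invariant under right translations. Soluble groups are amenable \cite{vN}.

Fix an automatic group $G$ and a deterministic automaton for $L$ in which every vertex lies on an accepted path. We identify a path from a given vertex with the word that it reads.

\begin{definition}
A vertex $v$ is {\it tame} if, for every loop $c$ at $v$, some positive power of $\bar c$ has centralizer of finite index in $G$. A path is {\it tame} if all its vertices after the first are tame.
\end{definition}

\begin{lemma}\label{le:tame}
There are an abelian subgroup $Z\lhd G$ with centralizer of finite index, and a finite set $F\subseteq G$, such that every tame path has value in $ZF$.
\end{lemma}

\begin{proof}
Let $c,d$ be nonempty loops at a tame vertex $v$, each returning to $v$ only at its end. For some $m>0$ the elements $\bar c^{\,m}$ and $\bar d^{\,m}$ commute. Insert $c^md^m$ and $d^mc^m$ into an accepted path through $v$. By (A1) these are the same word. So one of $c,d$ is a prefix of the other, and determinism gives $c=d$. Thus all loops at $v$ are powers of one, possibly empty, loop $c_v$.

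Choose a normal subgroup of finite index that centralizes a positive power of each $\bar c_v$, and let $Z$ be its centre. Each $\bar c_v$ has finite order modulo $Z$. Given a path with only tame vertices, cut it at the last visit to its first vertex, pass one edge, and repeat. This writes it as
$$c_{v_1}^{n_1}e_1c_{v_2}^{n_2}\cdots e_{k-1}c_{v_k}^{n_k}$$
with distinct vertices $v_i$ and edges $e_i$. So these paths have only finitely many values in $G/Z$. This remains true if one more edge is allowed at the start.
\end{proof}

\begin{theorem}\label{th:aut}
Every amenable automatic group is virtually abelian. In particular, this holds for soluble biautomatic groups.
\end{theorem}

\begin{proof}
Take $Z$ and $F$ from Lemma \ref{le:tame}. For a vertex $v$ and $f\in F$, let $X(v,f)$ be the set of values of accepted paths $p\sigma$, where $p$ ends at $v$, the path $\sigma$ is tame, and $\bar\sigma\in Zf$. Cut each accepted path at its last vertex that is not tame, if there is one. This shows that $G$ is the union of $ZF$ and the finitely many sets $X(v,f)$ with $v$ not tame. We shall prove that
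\begin{equation}\label{eq:claim}
\mu(X(v,f))>0\quad\text{implies that $v$ is tame.}
\end{equation}
Then $\mu(ZF)=1$, so $\mu(Z)>0$, and the abelian subgroup $Z$ has finite index.

Let $X=X(v,f)$ have positive measure, and let $c$ be a loop at $v$ with value $\gamma$. We must find a positive power of $\gamma$ with centralizer of finite index. Replacing $c$ by a power, we may assume that $\gamma$ centralizes $Z$. We may also assume that $\gamma$ has infinite order modulo $Z$, since otherwise we are done. The elements that commute with some positive power of $\gamma$ form a subgroup $C$ containing $Z$ and $\gamma$. It suffices to show that $C$ has finite index, for then $C$ is finitely generated and centralizes a single positive power of $\gamma$.

Take any $g_1,\dots,g_l\in G$ with $l>1/\mu(X)$. We show that two of them lie in the same right coset of $C$. Let $D$ be the union of the sets $D_g$ for $g=f^{-1}g_jg_k^{-1}f$, $1\le j,k\le l$, and put $n=|F||D|+|D|$. The $l$ translates $Xf^{-1}\gamma^ng_j$ have measure $\mu(X)$, so two of them meet. Since $\gamma$ centralizes $Z$, this gives
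\begin{equation}\label{eq:meet}
\bar p\,\gamma^nz\,g_j=\bar p'\gamma^nz'g_k,\qquad j\ne k,
\end{equation}
where $p\sigma$ and $p'\sigma'$ are paths as in the definition of $X$, with $\bar\sigma=zf$, $\bar\sigma'=z'f$ and $z,z'\in Z$. By symmetry, assume $|p|\le|p'|$.

The words $w=pc^n\sigma$ and $w'=p'c^n\sigma'$ belong to $L$, and $\bar wf^{-1}g_jg_k^{-1}f=\bar w'$. Put $w_i=w(|p'c^i|)$. By (A2),
\begin{equation}\label{eq:travel}
\bar p'\gamma^i\in\bar w_iD,\qquad 0\le i\le n.
\end{equation}
If $|p'c^i|\ge|pc^n|$, then $w_i$ is $pc^n$ followed by a tame path, so $\bar p'\gamma^i\in\bar p\,\gamma^nZFD$. This can happen for at most $|F||D|$ indices $i$, because the powers of $\gamma$ are distinct modulo $Z$.

More than $|D|$ indices remain. For them $w_i=pc^ie$, where $e$ is the prefix of $ccc\cdots$ of length $|p'|-|p|$, which does not depend on $i$. With $h=\bar p^{-1}\bar p'$, relation \eqref{eq:travel} becomes
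$$\gamma^{-i}h\gamma^i\in\bar eD.$$
Two of these conjugates must coincide, so $h\in C$. By \eqref{eq:meet},
$$g_jg_k^{-1}=z^{-1}\gamma^{-n}h\gamma^nz'\in C.$$
Thus $C$ has index less than $l$. This proves \eqref{eq:claim} and the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B} G. A. Bazhenova, On rational sets in finitely generated nilpotent groups, {\it Algebra and Logic} 39 (2000), 215--223.

\bibitem{E} D. B. A. Epstein, J. W. Cannon, D. F. Holt, S. V. F. Levy, M. S. Paterson and W. P. Thurston, {\it Word Processing in Groups}, Jones and Bartlett, 1992.

\bibitem{GS} S. M. Gersten and H. B. Short, Rational subgroups of biautomatic groups, {\it Ann. of Math.} 134 (1991), 125--158.

\bibitem{Gil2} R. H. Gilman, Groups with a rational cross-section, in {\it Combinatorial Group Theory and Topology}, Ann. of Math. Stud. 111, Princeton Univ. Press, 1987, 175--183.

\bibitem{Gil} R. H. Gilman, Formal languages and infinite groups, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 25, Amer. Math. Soc., 1996, 27--51.

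\bibitem{Mil} J. Milnor, Growth of finitely generated solvable groups, {\it J. Differential Geom.} 2 (1968), 447--449.

\bibitem{Mos} L. Mosher, Central quotients of biautomatic groups, arXiv:math/9404203.

\bibitem{vN} J. von Neumann, Zur allgemeinen Theorie des Masses, {\it Fund. Math.} 13 (1929), 73--116.

\bibitem{Rees} S. Rees, The development of the theory of automatic groups, arXiv:2205.14911.

\bibitem{R} V. Roman'kov, Polycyclic, metabelian or soluble of type (FP)$_\infty$ groups with boolean algebra of rational sets and biautomatic soluble groups are virtually abelian, arXiv:1511.00223.

\bibitem{Ros} J. M. Rosenblatt, Invariant measures and growth conditions, {\it Trans. Amer. Math. Soc.} 193 (1974), 33--53.

\end{thebibliography}

\end{document}
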